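\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,top=3cm,bottom=3cm,left=2.7cm,right=2.7cm]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=red]{hyperref}

\numberwithin{equation}{section}

\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Qs}{\mathcal{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Supp}{\operatorname{Supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
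\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{Minimal models for smooth foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth foliation $\Ff$ of any rank on a projective manifold of any dimension has a minimal model if $K_\Ff$ is big, and a Mori fiber space if $K_\Ff$ is not pseudo-effective. Cascini and Spicer proved this in corank one. We also construct minimal models when $K_\Ff$ is only pseudo-effective: for every smooth foliation of corank one, and in every corank unless some movable class makes both $\Ff$ and the tangent bundle semistable of slope zero. The proofs rely on bend-and-break for foliations and on recent theorems about the minimal model program for pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

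All varieties in this paper are complex. Some arguments take place on complex analytic spaces, and we indicate where they do.

\subsection{Minimal models of foliations}

If the canonical class of a foliation $\Ff$ is negative on a general complete intersection curve, then bend-and-break produces rational curves tangent to $\Ff$ \cite{Miy87,BM16}. Liu, Sun, and Jiang \cite{LSJ26} found the best possible bound for their degree. The larger aim is to remove these curves. One expects that finitely many $K_\Ff$-negative divisorial contractions and flips transform a mildly singular foliation into a \emph{minimal model}, on which $K_\Ff$ is nef, or into a \emph{Mori fiber space}.

This program has been developed on surfaces \cite{McQ08,Bru15}, on threefolds \cite{Spi20,CS21}, and for algebraically integrable foliations \cite{ACSS21,CHLX23}; see the survey \cite{CS26a}. For transcendental foliations in arbitrary dimension, the closest result to ours is due to Cascini and Spicer \cite[Theorem~1.1]{CS26b}. They treat smooth foliations of corank one such that $K_\Ff$ is big or not pseudo-effective.

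\subsection{Minimal models of smooth foliations}

A foliation on a manifold $X$ is \emph{smooth} if it is a subbundle of $T_X$. We call a nonzero movable class $\gamma\in N_1(X)_\Rr$ \emph{neutral} for $\Ff$ if
\[
K_\Ff\cdot\gamma=K_X\cdot\gamma=0\qquad\text{and}\qquad T_X\text{ is $\gamma$-semistable.}
\]
Our first theorem has no restriction on the corank, and it weakens the bigness assumption.

\begin{thm}[Main theorem]\label{thm:main}
Let $\Ff$ be a smooth foliation of any rank on a smooth projective variety $X$. Then the $K_\Ff$-MMP can be run, and the following hold.
\begin{enumerate}
\item If $K_\Ff$ is big, then every $K_\Ff$-MMP ends with a minimal model.
\item More generally, the same is true if $K_\Ff$ is pseudo-effective and no class is neutral for $\Ff$.
\item If $K_\Ff$ is not pseudo-effective, then the $K_\Ff$-MMP with scaling of an ample divisor ends with a Mori fiber space whose fibers are tangent to the foliation.
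\end{enumerate}
\end{thm}

\begin{cor}\label{cor:general-type}
Every smooth foliation on a smooth projective variety of general type has a minimal model.
\end{cor}

In corank one we also treat the neutral classes. Together with Theorem~\ref{thm:main}(3), this settles the existence problem for these foliations.

\begin{thm}\label{thm:corank-one}
Let $\Ff$ be a smooth foliation of corank one on a smooth projective variety. If $K_\Ff$ is pseudo-effective, then some $K_\Ff$-MMP ends with a minimal model.
\end{thm}

We prove versions of both theorems for singular foliations with boundary whose leaves are klt; see Theorems~\ref{thm:termination}, \ref{thm:mfs}, and~\ref{thm:corank-one-pairs}.

\begin{rem}[Inputs and limits]\label{rem:limits}
Besides \cite{LSJ26}, we use two recent preprints. Theorem~\ref{thm:main} uses Hashizume's termination theorem for klt pairs with big boundary \cite{Has26}. Theorem~\ref{thm:corank-one} uses the existence of minimal models for generalized pairs \cite{OAI26}. An input of the second kind is to be expected, because the projection $Y\times\Pp^1\to\Pp^1$ defines a smooth foliation for every manifold $Y$.

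We do not settle the problem for all smooth foliations. The remaining case is that of corank at least two, with $K_\Ff$ pseudo-effective and with a neutral class.
\end{rem}

\subsection{Strategy of the proof}\label{subsec:strategy}

Write $K_\Ff=K_X+a$, where $a$ is the first Chern class of the normal bundle. By Bott's connection \cite{Bot70}, $a$ vanishes on curves tangent to $\Ff$. Following \cite{CS26b}, we use this to realize the $K_\Ff$-MMP as a $K_X$-MMP, and we keep track of local first integrals along the way. The argument has four steps.

\smallskip\noindent\textit{Step 1: Subadjunction.}
As in \cite{ACSS21}, we look for negative curves in a component $W$ of a base locus. In corank one, $W$ is tangent to $\Ff$ or generically transverse to it. In higher corank there are intermediate cases. We treat all of them on one analytic space, formed by the leaves through $W$. This space is a variant of the graph neighborhood of \cite{BM16,KST07}. On it we prove an inequality modeled on Kawamata's subadjunction \cite{Kaw98}. Bend-and-break then gives a tangent rational curve in each negative extremal ray.

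\smallskip\noindent\textit{Step 2: Descent of first integrals.}
We need every curve in the ray to be tangent, not just one. For this we apply Step~1 a second time, to the lift of $\Ff$ to the projectivized conormal bundle. The fibers of a birational extremal contraction are simply connected, so the first integrals descend.

\smallskip\noindent\textit{Step 3: Termination.}
The whole MMP lifts to the flag bundle of the conormal bundle, and all tautological classes vanish on the lifted rays. Either these classes supply a big boundary, so that \cite{Has26} applies, or duality produces a neutral class.

\smallskip\noindent\textit{Step 4: Corank one.}
We show that either $-a$ is nef, or $a+z$ is nef for some nef class $z$ of degree zero on every rational curve. This turns the problem into an MMP for a generalized pair. We obtain $z$ by lifting a line bundle to $\Omega^1$ with a Zariski decomposition and a vanishing theorem. That device is familiar from the classification of foliated surfaces \cite{McQ08,Bru15}; see also \cite{Tou13} for pseudo-effective line subsheaves of $\Omega^1$.

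\subsection{Outline of the paper}

Section~\ref{sec:prelim} contains the definitions and the results that we quote. Sections~\ref{sec:subadjunction} and~\ref{sec:rays} carry out Step~1. Sections~\ref{sec:mmp}, \ref{sec:termination}, and~\ref{sec:corank-one} carry out Steps~2, 3, and~4. The results stated above are deduced in Section~\ref{sec:proof}.

\subsection{Use of generative AI}

This paper, including its proofs, was produced by an AI system. It has not been checked by a human expert.

\section{Notation, conventions, and preliminaries}\label{sec:prelim}

\subsection{Conventions}

Our terminology for pairs is that of \cite{KM98,BCHM10}. A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\Ff\subset T_X$ closed under the bracket, and $K_\Ff=-c_1(\Ff)$. A class in $N_1(X)_\Rr$ is \emph{movable} if it is nonnegative on effective Cartier divisors.

We use three standard facts on complex analytic spaces:
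\begin{itemize}
\item relative Kawamata--Viehweg vanishing \cite{Nak87};
\item inversion of adjunction for plt pairs \cite[Theorem~5.50]{KM98};
\item the description of the lc centers of a dlt pair \cite[Theorem~4.16]{Kol13}.
\end{itemize}
See \cite{Fuj22} for the analytic setting.

\subsection{Haefliger structures}

The following notion \cite{Hae71} records local first integrals together with their transition maps.

\begin{defn}\label{defn:haefliger}
A \emph{Haefliger structure} of codimension $q$ on a complex variety $X$ consists of an analytic open cover $\{U_\alpha\}$, holomorphic maps $\varphi_\alpha\colon U_\alpha\to\Cc^q$ called \emph{charts}, and germs of biholomorphisms
\[
\tau^x_{\alpha\beta}\colon(\Cc^q,\varphi_\beta(x))\to(\Cc^q,\varphi_\alpha(x)),\qquad x\in U_\alpha\cap U_\beta.
\]
We require that $\varphi_\alpha=\tau^x_{\alpha\beta}\circ\varphi_\beta$ near $x$, that a representative of $\tau^x_{\alpha\beta}$ induces $\tau^{x'}_{\alpha\beta}$ for all $x'$ near $x$, and that the germs satisfy the cocycle condition.

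The bundles $\varphi_\alpha^*\Omega^1_{\Cc^q}$ glue to the \emph{conormal bundle} $\Vv$, which comes with a map $\Vv\to\Omega^1_X$. We put
\[
a=-c_1(\Vv).
\]
If $X$ is normal and projective, these objects are algebraic, and the kernel of $T_X\to\Vv^\vee$ is the \emph{induced foliation}. A closed subset of $X$ is \emph{tangent} if all charts are locally constant on it.
\end{defn}

Haefliger structures and their conormal bundles pull back under arbitrary morphisms.

\begin{lem}\label{lem:tangent}
Let $X$ be a projective variety with a Haefliger structure.
\begin{enumerate}
\item If $C$ is a tangent curve, then $a\cdot C=0$.
\item A rational curve on which $\Vv$ is nef is tangent.
\item A closed subset $\Phi$ is tangent if any two of its points are joined by a chain of tangent curves.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the transition matrices of $\Vv$ are locally constant on $C$. For (2), every map from a nef bundle on $\Pp^1$ to $\Omega^1_{\Pp^1}$ is zero.

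For (3), we may assume that the cover is finite. The germs $\tau^x_{\alpha\beta}$ are then represented by countably many maps. Along a path in a chain of tangent curves, the value of a chart changes by a finite composition of these maps. Thus each $\varphi_\alpha(\Phi\cap U_\alpha)$ is countable, and $\varphi_\alpha$ is locally constant on $\Phi$.
\end{proof}

\subsection{Leafwise klt triples}

Let $U$ be a normal complex space and let $B\ge0$ be a $\Qq$-divisor with $K_U+B$ $\Qq$-Cartier. A scheme-theoretic fiber $L$ of a holomorphic map $\varphi\colon U\to\Cc^q$ is a \emph{klt fiber} if $\varphi$ is flat along $L$, the space $L$ is normal, $\Supp B$ contains no component of $L$, and $(L,B|_L)$ is klt.

\begin{lem}\label{lem:local-criterion}
Let $L=\varphi^{-1}(y)$ and $H_j=\{\varphi_j=y_j\}$. Let $U^\circ$ be the open set where $U$ is smooth, $\varphi$ is a submersion, and $B=0$. The following are equivalent.
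\begin{enumerate}[(i)]
\item $L$ is a klt fiber.
\item Near $L$, the pair $(U,B+H_1+\dots+H_q)$ is lc and each of its lc centers meets $U^\circ$.
\end{enumerate}
If they hold, then $(U,B)$ is klt near $L$.
\end{lem}

\begin{proof}
Assume (i). The spaces $H_1\cap\dots\cap H_j$ are normal near $L$. Work near a point of $L$, and choose an effective Cartier divisor $\Theta$ that contains $U\setminus U^\circ$ but not $L$. For small $\varepsilon>0$ the pair $(L,(B+\varepsilon\Theta)|_L)$ is klt. Apply plt inversion of adjunction $q$ times, lowering the new coefficient from $1$ to $1-\delta$ each time. It follows that
\[
\bigl(U,\,B+\varepsilon\Theta+(1-\delta)(H_1+\dots+H_q)\bigr)
\]
is klt for all $0<\delta\le 1$. This gives (ii) and the last assertion.

Assume (ii). Then the pair in (ii) is dlt and $(U,B)$ is klt, so $U$ is Cohen--Macaulay. Every component of $L$ is an lc center, so it meets $U^\circ$. Thus $L$ is generically reduced of pure codimension $q$. Hence $\varphi$ is flat along $L$ and $L$ is reduced. All lc centers meet $U^\circ$, so they have codimension at most $q$. The components of $L$ are therefore minimal lc centers of a dlt pair. They are disjoint and normal, and adjunction makes them klt.
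\end{proof}

\begin{defn}\label{defn:leafwise-klt}
A \emph{leafwise klt triple} $(X,\Ff,B)$ consists of a normal projective variety $X$, a $\Qq$-divisor $B\ge0$ with $K_X+B$ $\Qq$-Cartier, and a Haefliger structure whose charts have only klt fibers. Here $\Ff$ denotes the induced foliation.
\end{defn}

A smooth foliation gives a leafwise klt triple with $B=0$, by the theorem of Frobenius. The definition is a variant of quasi-smoothness in \cite{CS26b}. By Lemma~\ref{lem:local-criterion}, $(X,B)$ is klt. The charts are submersions outside a set of codimension two, so
\begin{equation}\label{eq:KF}
K_\Ff=K_X+a.
\end{equation}

\subsection{Results used in the proofs}

\begin{thm}[{\cite[Theorem~1.1]{LSJ26}}]\label{thm:bb}
Let $\Gg$ be a foliation of rank at most $r$ on a normal projective variety. Let $\Gamma$ be a general complete intersection curve of large multiples of ample divisors, with $K_\Gg\cdot\Gamma<0$. Let $P$ be an ample divisor. Then a general point of $\Gamma$ lies on a rational curve $\Sigma$ tangent to $\Gg$ with
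\[
P\cdot\Sigma\le(r+1)\frac{P\cdot\Gamma}{-K_\Gg\cdot\Gamma}.
\]
\end{thm}

\begin{thm}[{\cite[Theorem~1.1]{Has26}}]\label{thm:hashizume}
Let $(X,\Delta)$ be a projective $\Qq$-factorial klt pair with $\Delta$ big. Then every $(K_X+\Delta)$-MMP terminates.
\end{thm}

\begin{thm}[\cite{OAI26}, {\cite[Theorem~4.1]{HL22}}]\label{thm:gpair}
Let $(X,B)$ be a projective $\Qq$-factorial klt pair with rational boundary. Let $M$ be a nef $\Qq$-divisor such that $K_X+B+M$ is pseudo-effective. Then the $(K_X+B+M)$-MMP with scaling of an ample divisor terminates.
\end{thm}

Here \cite{OAI26} provides a minimal model of the generalized pair, and \cite{HL22} deduces termination with scaling from its existence. We use Theorem~\ref{thm:gpair} only in Section~\ref{sec:corank-one}.

\begin{thm}[\cite{HM07,Tak03}]\label{thm:fibers}
Let $(X,B)$ be a projective klt pair.
\begin{enumerate}
\item If $f\colon X\to Z$ is a contraction and $-(K_X+B)$ is $f$-ample, then the fibers of $f$ are rationally chain connected. If $f$ is also birational, they are simply connected.
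\item If $X'\to X$ is a resolution, then its fibers are rationally chain connected, and every rational curve on $X$ is the image of a rational curve on $X'$.
\end{enumerate}
\end{thm}

The statements about rational curves are from \cite{HM07}. For simple connectedness, note that $Z$ carries a klt boundary. Take a contractible neighborhood $V$ of a point of $Z$ such that $f^{-1}(V)$ retracts onto the fiber. By \cite[Theorem~1.1]{Tak03}, both $V$ and $f^{-1}(V)$ have the fundamental group of a common resolution.

\section{Subadjunction on a component of a base locus}\label{sec:subadjunction}

\begin{setup}\label{setup:W}
Let $(X,\Ff,B)$ be a leafwise klt triple, let $L$ be a Cartier divisor on $X$, and let $W$ be an irreducible component of $\Bs|L|$ of positive dimension. We allow $W=X$. Let $\nu\colon W^\nu\to X$ be the normalization of $W$. Let $\Gg$ be the foliation on $W^\nu$ induced by the pulled-back Haefliger structure. Let $W^*\subset W^\nu$ be the open set where $W^\nu$ and $\Gg$ are smooth and $\nu$ is locally injective.
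\end{setup}

The complement of $W^*$ has codimension at least two. Indeed, the complement of the diagonal in $W^\nu\times_XW^\nu$ has dimension less than $\dim W$. Its closure therefore meets the diagonal in codimension at least two, and $\nu$ is locally injective elsewhere.

\subsection{The space of leaves through \texorpdfstring{$W$}{W}}

\begin{lem}\label{lem:tube}
In Set-up~\ref{setup:W}, there are a connected analytic klt pair $(T,B_T)$ and holomorphic maps
\[
W^*\xrightarrow{\ j\ }T\xrightarrow{\ \pi\ }X,\qquad \pi\circ j=\nu,
\]
with the following properties.
\begin{enumerate}
\item $S=j(W^*)$ is an irreducible component of $\pi^{-1}(\Bs|L|)$.
\item $j\colon W^*\to S$ is the normalization and is a homeomorphism.
\item $j^*(K_T+B_T)\sim_\Qq\nu^*(K_\Ff+B)+K_{W^*}-K_\Gg$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $W^*$ by small open sets $W_i$ on which $\nu$ is injective, such that $\nu(W_i)$ lies in the domain $U_i$ of a chart $\varphi_i$. We may assume that $\Gg|_{W_i}$ is defined by a surjective submersion $\psi_i\colon W_i\to V_i$ with connected fibers. Then $\varphi_i\circ\nu=h_i\circ\psi_i$ for a holomorphic map $h_i\colon V_i\to\Cc^q$. Put
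\[
T_i=V_i\times_{\Cc^q}U_i,\qquad j_i=(\psi_i,\nu)\colon W_i\to T_i.
\]
The map $T_i\to V_i$ is flat and its fibers are fibers of $\varphi_i$, so $T_i$ is normal. Let $B_{T_i}$ be the pullback of $B$. It is defined over the locus where $\varphi_i$ is a submersion, whose complement in $T_i$ has codimension at least two. Then $K_{T_i/V_i}+B_{T_i}$ is canonically the pullback of $K_\Ff+B$. By Lemma~\ref{lem:local-criterion}, $(T_i,B_{T_i})$ is klt.

For $w\in W_i\cap W_k$ there is a unique germ of biholomorphism $\delta_{ik}$ with $\psi_i=\delta_{ik}\circ\psi_k$ near $w$. Since $\psi_k$ is a submersion, $h_i\circ\delta_{ik}=\tau_{ik}^{\nu(w)}\circ h_k$. Thus $(t,x)\mapsto(\delta_{ik}(t),x)$ is an isomorphism of germs
\[
(T_k,j_k(w))\to(T_i,j_i(w)).
\]
These isomorphisms satisfy the cocycle condition. After shrinking, each $j_i$ is a finite map and a closed topological embedding. So the germs of the $T_i$ along $j_i(W_i)$ glue to a Hausdorff complex space $T$, by the usual gluing of germs along a paracompact subspace (cf.\ \cite{WB59}). The maps $j_i$ and the projections to $X$ glue to $j$ and $\pi$. The line bundles $\psi_i^*K_{V_i}$ glue to $K_{W^*}-K_\Gg$, which proves (3).

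Near a general point $w\in W_i$, the map $\nu$ is an embedding and $h_i$ is an immersion. So $\pi$ embeds the germ $(T,j(w))$ in $X$, and it identifies the germ of $S$ with that of $W$. This proves (1). It also shows that $j\colon W^*\to S$ is bimeromorphic, which proves (2).
\end{proof}

\subsection{The subadjunction inequality}

\begin{prop}\label{prop:subadjunction}
In Set-up~\ref{setup:W}, let $\Gamma\subset W^\nu$ be a general complete intersection curve of very ample divisors. If $L\cdot\Gamma\le0$, then
\[
K_\Gg\cdot\Gamma\le(K_\Ff+B)\cdot\Gamma.
\]
\end{prop}

\begin{proof}
We have $\Gamma\subset W^*$. Use the notation of Lemma~\ref{lem:tube}. If $S=T$, then $j$ is an isomorphism, and the claim follows from Lemma~\ref{lem:tube}(3) and $B_T\cdot\Gamma\ge0$. So let $S\ne T$, and suppose that
\[
d=(K_\Gg-K_\Ff-B)\cdot\Gamma>0.
\]

\smallskip\noindent\emph{Tie breaking.}
Shrink $T$ to a relatively compact neighborhood of $j(\Gamma)$ whose preimage in $W^*$ is connected. We keep the names $W^*$ and $S$. Let $\mathfrak b$ be the base ideal of $|L|$, and take a projective log resolution $\mu\colon T'\to T$ of $(T,B_T)$ and $\mathfrak b\Oo_T$. Write
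\[
K_{T'}+B'=\mu^*(K_T+B_T),\qquad \mathfrak b\Oo_{T'}=\Oo_{T'}(-N),\qquad M=\mu^*\pi^*L-N.
\]
Then $M$ is globally generated. We may assume that there is a $\Qq$-divisor $\Theta\ge0$ such that $-\Theta$ is $\mu$-ample, and that $B'$, $N$, and $\Theta$ are supported on one simple normal crossing divisor.

Let $E_1,\dots,E_l$ be the components of $N$ with image $S$. Let $b_i,n_i,\theta_i$ be their coefficients in $B',N,\Theta$. After perturbing $\Theta$, the numbers $\theta_i/n_i$ are distinct. For a small rational number $\varepsilon>0$, put
\[
c=\min_i\frac{1-b_i-\varepsilon\theta_i}{n_i}>0.
\]
The minimum is attained by a single divisor $E$, which is independent of $\varepsilon$. Write
\[
B'+\varepsilon\Theta+cN=E+\Delta+I-J.
\]
Here $\Delta$ is the fractional part, and $I,J$ are effective integral divisors with no common component. The divisor $J$ is $\mu$-exceptional. Every component of $I$ is a component of $N$, because $(T,B_T)$ is klt and $\varepsilon$ is small. Hence $\mu(I)$ does not contain $S$. We have
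\begin{equation}\label{eq:tie}
J-I-E\sim_\Qq K_{T'}+\Delta-\varepsilon\Theta+cM-\mu^*(K_T+B_T+c\pi^*L).
\end{equation}

\smallskip\noindent\emph{A direct image that is an ideal.}
The map $E\to S$ lifts to a map $g\colon E\to W^*$. By \eqref{eq:tie} and relative vanishing,
\[
\mu_*\Oo_{T'}(J-I)\to\mu_*\Oo_E(J-I)
\]
is surjective, and $R^ig_*\Oo_E(J-I)=0$ for $i>0$. The source of this surjection is the ideal $\mu_*\Oo_{T'}(-I)$, which is trivial at a general point of $S$. Therefore
\[
\mathcal J=g_*\Oo_E(J-I)
\]
is isomorphic to a nonzero ideal of $\Oo_{W^*}$.

\smallskip\noindent\emph{Restriction to the curve.}
Replace $\Gamma$ by a general nearby complete intersection curve; this choice can be made independently of $\varepsilon$. Then $E_\Gamma=g^{-1}(\Gamma)$ is a projective manifold of the expected dimension, the support of $\Delta|_{E_\Gamma}$ has simple normal crossings, and $\mathcal J\Oo_\Gamma\ne0$. Since the higher direct images vanish, cutting by one hypersurface at a time gives
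\[
g_*\Oo_{E_\Gamma}(J-I)=\mathcal J\otimes\Oo_\Gamma.
\]
This sheaf has a nonzero map to $\Oo_\Gamma$. So $H^1(\Gamma,\mathcal J\otimes K_\Gamma)$ surjects onto $H^1(\Gamma,K_\Gamma)\ne0$. By the Leray spectral sequence,
\begin{equation}\label{eq:nonzero}
H^1\bigl(E_\Gamma,\Oo_{E_\Gamma}(J-I+g^*K_\Gamma)\bigr)\ne0.
\end{equation}

On the other hand, $K_{E_\Gamma}=K_E|_{E_\Gamma}+g^*(K_\Gamma-K_{W^*})$. Thus \eqref{eq:tie} and Lemma~\ref{lem:tube}(3) give, on $E_\Gamma$,
\[
J-I+g^*K_\Gamma\sim_\Qq K_{E_\Gamma}+\Delta+\bigl(-\varepsilon\Theta+cM+g^*\delta\bigr),
\]
where $\delta=(K_\Gg-K_\Ff-B-cL)|_\Gamma$. Now $\deg\delta\ge d>0$ for every $\varepsilon$, the divisor $M$ is nef, and $-\Theta$ is $g$-ample. So the divisor in parentheses is ample for small $\varepsilon$. Kawamata--Viehweg vanishing contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Negative extremal rays}\label{sec:rays}

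We need the following form of the cone theorem. For corank one, compare \cite[Theorem~1.2]{CS26b}.

\begin{prop}\label{prop:rays}
Let $(X,\Ff,B)$ be a leafwise klt triple of rank $r$. Every $(K_\Ff+B)$-negative extremal ray $R\subset\NE(X)$ is spanned by a tangent rational curve $C$ with $-(K_\Ff+B)\cdot C\le r+1$. In particular, $a\cdot R=0$ and $R$ is $(K_X+B)$-negative.
\end{prop}

\begin{proof}
Suppose first that $R$ is exposed, say $R=H^\perp\cap\NE(X)$ for a nef $\Rr$-divisor $H$. After scaling $H$, we may assume that $A=H-(K_\Ff+B)$ is ample.

Let $W$ be an irreducible component of the augmented base locus $\mathbf B_+(H)$. By \cite[Theorem~1.4]{Bir17}, this locus is the union of the positive-dimensional subvarieties on which $H$ is not big. Hence $w=\dim W>0$ and $H|_W$ is not big. Choose a $\Qq$-divisor $L_0$ with stable base locus $\mathbf B_+(H)$ such that $H-L_0$ is ample. Let $L$ be a Cartier multiple of $L_0$ with $\Bs|L|=\mathbf B_+(H)$. We are in Set-up~\ref{setup:W}.

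Let $e\le w-1$ be the numerical dimension of $H|_W$. As $\eta\to0^+$, we have on $W^\nu$
\[
H\cdot(H+\eta A)^{w-1}=O(\eta^{w-e}),\qquad A\cdot(H+\eta A)^{w-1}\ge\eta^{w-1-e}\,H^e\cdot A^{w-e}.
\]
Approximate $H+\eta A$ by ample $\Qq$-divisors. We obtain classes $\gamma_k$ on $W^\nu$, each proportional to the class of a complete intersection curve, with
\[
A\cdot\gamma_k=1,\qquad H\cdot\gamma_k\to0.
\]
Since $H-L_0$ is ample, $L\cdot\gamma_k<0$ for large $k$. Proposition~\ref{prop:subadjunction} gives
\[
-K_\Gg\cdot\gamma_k\ge1-H\cdot\gamma_k.
\]

Choose $t_k\to\infty$ with $t_kH\cdot\gamma_k\to0$. Choose $\Qq$-divisors $P_k$ such that both $\frac1kA\pm(P_k-A-t_kH)$ are ample. The rank of $\Gg$ is at most $r$, so we may apply Theorem~\ref{thm:bb} with $P_k$. The images in $X$ of the resulting curves are tangent rational curves $C_k$ with
\[
\limsup_{k\to\infty}\,(A+t_kH)\cdot C_k\le r+1.
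\]
They have bounded degree, so they lie in finitely many numerical classes. For large $k$ we get $H\cdot C_k=0$ and $A\cdot C_k\le r+1$. This proves the first claim for $R$, and the second follows from Lemma~\ref{lem:tangent}(1) and \eqref{eq:KF}.

Now let $R$ be any $(K_\Ff+B)$-negative extremal ray. By Straszewicz's theorem it is a limit of exposed rays, so $a\cdot R=0$. Thus $R$ is $(K_X+B)$-negative. The cone theorem for the klt pair $(X,B)$ shows that $R$ is itself exposed.
\end{proof}

\section{The steps of the minimal model program}\label{sec:mmp}

\begin{setup}\label{setup:contraction}
Let $(X,\Ff,B)$ be a $\Qq$-factorial leafwise klt triple, and let $R$ be a $(K_\Ff+B)$-negative extremal ray. By Proposition~\ref{prop:rays}, $R$ is $(K_X+B)$-negative. Let $f\colon X\to Z$ be its contraction.
\end{setup}

\subsection{Tangency of the fibers}

\begin{lem}\label{lem:fibers-tangent}
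In Set-up~\ref{setup:contraction}, every fiber of $f$ is tangent.
\end{lem}

\begin{proof}
We claim that $\Vv$ is nef on every curve contracted by $f$. If $q\le1$, this follows from $a\cdot R=0$.

Let $q\ge2$, and let $p\colon\widetilde X=\Pp(\Vv)\to X$ be the bundle of rank one quotients. A chart $\varphi_\alpha$ lifts to
\[
p^{-1}(U_\alpha)=U_\alpha\times\Pp^{q-1}\to\Cc^q\times\Pp^{q-1}=\Pp(\Omega^1_{\Cc^q}),
\]
and the transition germs act on the target through their differentials. Composing with affine charts of the target gives a Haefliger structure on $\widetilde X$. Its charts have the same fibers as those of $X$. So we obtain a leafwise klt triple $(\widetilde X,\widetilde\Ff,p^*B)$ with
\[
K_{\widetilde\Ff}+p^*B=p^*(K_\Ff+B).
\]
The transition functions of $\Oo_{\widetilde X}(1)$ are pulled back under the charts. Hence this line bundle has degree zero on every tangent curve in $\widetilde X$.

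The face $\NE(\widetilde X/Z)$ of $\NE(\widetilde X)$ has dimension two. One of its extremal rays is spanned by a line in a fiber of $p$. The other ray $\widetilde R$ maps onto $R$, so it is negative for $K_{\widetilde\Ff}+p^*B$. By Proposition~\ref{prop:rays}, $\widetilde R$ contains a tangent curve, so $\Oo_{\widetilde X}(1)\cdot\widetilde R=0$. Thus $\Oo_{\widetilde X}(1)$ is nef over $Z$, which proves the claim.

By Lemma~\ref{lem:tangent}(2), every rational curve in a fiber of $f$ is tangent. We conclude by Theorem~\ref{thm:fibers}(1) and Lemma~\ref{lem:tangent}(3).
\end{proof}

\subsection{Descent of the Haefliger structure}

\begin{lem}\label{lem:descent}
In Set-up~\ref{setup:contraction}, assume that $f$ is birational. Then the Haefliger structure of $X$ is the pullback of a Haefliger structure on $Z$.
\end{lem}

\begin{proof}
Let $\Phi$ be a fiber of $f$. By Lemma~\ref{lem:fibers-tangent}, the germs $\tau^x_{\alpha\beta}$ are locally constant in $x\in\Phi$. They therefore define a holonomy representation of $\pi_1(\Phi)$, and this group is trivial by Theorem~\ref{thm:fibers}(1). So there are germs of biholomorphisms
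\[
\sigma^x_\alpha\colon(\Cc^q,\varphi_\alpha(x))\to(\Cc^q,0),
\]
locally constant in $x\in\Phi\cap U_\alpha$, with $\sigma^x_\alpha\circ\tau^x_{\alpha\beta}=\sigma^x_\beta$. Since $\Phi$ is compact, the germs $\sigma^x_\alpha\circ\varphi_\alpha$ glue to a single chart on a neighborhood of $\Phi$. We may take this neighborhood to be the preimage of an open subset of $Z$. The chart descends to that subset because $f_*\Oo_X=\Oo_Z$.

The transition germs between two such charts are locally constant on each fiber of $f$. The fibers are compact and connected, so these germs descend too.
\end{proof}

\begin{prop}\label{prop:step}
In Set-up~\ref{setup:contraction}, assume that $f$ is birational. Let $X^+=Z$ if $f$ is divisorial, and let $X^+\to Z$ be the $(K_X+B)$-flip if $f$ is small. Let $\Ff^+$ and $B^+$ be the birational transforms of $\Ff$ and $B$. Then $(X^+,\Ff^+,B^+)$ is a $\Qq$-factorial leafwise klt triple. The conormal bundles of $X$ and $X^+$ are pullbacks of the same bundle on $Z$. In particular, $X\dashrightarrow X^+$ is a step of the $(K_\Ff+B)$-MMP.
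\end{prop}

\begin{proof}
The flip exists by \cite{BCHM10}. Give $X^+$ the pullback of the Haefliger structure of Lemma~\ref{lem:descent}. Let $\varphi$ be a chart on $Z$, let $y\in\Cc^q$, and let $H_j=\{\varphi_j=y_j\}$. Over the domain of $\varphi$, compare the pairs
\[
\Bigl(X,B+\sum H_j\Bigr)\qquad\text{and}\qquad\Bigl(X^+,B^++\sum H_j\Bigr).
\]
The $H_j$ come from $Z$. By \cite[Lemma~3.38]{KM98}, discrepancies do not decrease from the first pair to the second. They increase strictly for divisors whose center on $Z$ lies in the image of the exceptional locus of $f$.

The first pair satisfies Lemma~\ref{lem:local-criterion}(ii). Hence the second pair is lc. Each of its lc centers is the transform of an lc center of the first pair, and $X^+\dashrightarrow X$ is an isomorphism at its general point. So the second pair also satisfies Lemma~\ref{lem:local-criterion}(ii), and the new triple is leafwise klt. The last assertion follows from \eqref{eq:KF}, since $a$ comes from $Z$ on both sides.
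\end{proof}

Thus the $(K_\Ff+B)$-MMP can be run for every $\Qq$-factorial leafwise klt triple, and it is a $(K_X+B)$-MMP with $a$-trivial steps. If it stops, the result is a minimal model or a Mori fiber space with tangent fibers.

\section{Termination}\label{sec:termination}

\subsection{Lifting to the flag bundle}

\begin{thm}\label{thm:termination}
Let $(X,\Ff,B)$ be a $\Qq$-factorial leafwise klt triple with an infinite $(K_\Ff+B)$-MMP. Then there is a nonzero movable class $\gamma$ on $X$ such that $(K_\Ff+B)\cdot\gamma\le0$ and $\Vv$ is $\gamma$-semistable of slope zero. In particular, every $(K_\Ff+B)$-MMP terminates if $K_\Ff+B$ is big.
\end{thm}

\begin{proof}
Let $p\colon Y=\Fl(\Vv)\to X$ be the bundle of complete flags. Let $\Lambda\subset N^1(Y)_\Rr$ be the span of the tautological line bundles. Then
\[
N^1(Y)_\Rr=p^*N^1(X)_\Rr+\Lambda,\qquad p^*a\in\Lambda,\qquad K_{Y/X}\in\Lambda.
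\]
Let $X_i\to Z_i\leftarrow X_{i+1}$ be the steps of the MMP. By Proposition~\ref{prop:step}, the conormal bundle descends to each $Z_i$. Passing to flag bundles gives a sequence of divisorial contractions and flips $Y_i\dashrightarrow Y_{i+1}$, starting from the $\Qq$-factorial klt pair $(Y,p^*B)$. The transforms of all classes in $\Lambda$ vanish on the contracted rays. The transform of $p^*(K_X+B)$ is negative on them.

Suppose that the affine space $p^*(K_X+B)+\Lambda$ meets the big cone. Then it contains the class of a big effective $\Qq$-divisor $\Theta$. For small $\varepsilon>0$ the pair $(Y,p^*B+\varepsilon\Theta)$ is klt, and the lifted sequence is an infinite MMP for it. This contradicts Theorem~\ref{thm:hashizume}.

By the separation theorem, there is thus a nonzero movable class $\widetilde\gamma$ on $Y$ which vanishes on $\Lambda$ and is nonpositive on $p^*(K_X+B)$. Put $\gamma=p_*\widetilde\gamma$. This class is movable, and it is nonzero because $\Lambda$ and $p^*N^1(X)_\Rr$ span $N^1(Y)_\Rr$. Moreover $a\cdot\gamma=0$ and $(K_\Ff+B)\cdot\gamma\le0$.

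Let $\mathcal S\subset\Vv$ be a subsheaf of rank $k$, and let $\Qs_k$ be the tautological quotient of $p^*\Vv$ of rank $k$. The map $p^*\mathcal S\to\Qs_k$ is generically an isomorphism, so $c_1(\Qs_k)-p^*c_1(\mathcal S)$ is effective. Intersecting with $\widetilde\gamma$ gives $c_1(\mathcal S)\cdot\gamma\le0$. Hence $\Vv$ is $\gamma$-semistable.
\end{proof}

\subsection{Mori fiber spaces}

\begin{thm}\label{thm:mfs}
Let $(X,\Ff,B)$ be a $\Qq$-factorial leafwise klt triple such that $K_\Ff+B$ is not pseudo-effective. Then the $(K_\Ff+B)$-MMP with scaling of an ample divisor exists and ends with a Mori fiber space with tangent fibers.
\end{thm}

\begin{proof}
Let $A\ge0$ be a general ample $\Qq$-divisor such that $(X,B+A)$ is klt and $K_\Ff+B+A$ is nef. Suppose that we have reached $X_i$. Put $D_i=K_{\Ff_i}+B_i$, and let $\lambda_i$ be the least $\lambda\ge0$ such that $D_i+\lambda A_i$ is nef. By induction, $(X_i,B_i+\lambda_iA_i)$ is klt and $K_\Ff+B+\lambda_iA$ is pseudo-effective. So there is a rational number $\delta>0$, independent of $i$, with $\lambda_i>\delta$.

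Every $(D_i+\delta A_i)$-negative extremal ray is $D_i$-negative. By Proposition~\ref{prop:rays} it is $a$-trivial, and hence negative for $K_{X_i}+B_i+\delta A_i$. There are finitely many such rays, because $A_i$ is big \cite[Corollary~3.8.2]{BCHM10}. One of them is therefore trivial for $D_i+\lambda_iA_i$, and we use it for the next step. This step is also trivial for $K_{X_i}+B_i+\lambda_iA_i$, so the induction continues.

The sequence is a $(K_X+B+\delta A)$-MMP, and it terminates by Theorem~\ref{thm:hashizume}. Since $\lambda_i>0$ for all $i$, it ends with a Mori fiber space. Its fibers are tangent by Lemma~\ref{lem:fibers-tangent}.
\end{proof}

\section{Corank one}\label{sec:corank-one}

We call a divisor class \emph{rationally null} if it has degree zero on every rational curve. The main result of this section is the following.

\begin{prop}\label{prop:nef}
Let $X$ be a smooth projective variety with a Haefliger structure of codimension one whose charts are nonconstant. Then either $-a$ is nef, or there is a nef and rationally null $\Qq$-divisor $z$ such that $a+z$ is nef.
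\end{prop}

We use three facts about a smooth projective surface $T$.
\begin{enumerate}[(S1)]
\item If $C\subset T$ is a smooth curve or is empty, then no line subsheaf of $\Omega^1_T(\log C)$ is big. This is Bogomolov--Sommese vanishing \cite[Corollary~6.9]{EV92}.
\item If $L$ is a divisor with $L\equiv P+\Delta$, where $P$ is nef and big, $\Delta\ge0$, and $\lfloor\Delta\rfloor=0$, then $H^1(T,\Oo_T(-L))=0$ \cite[Theorem~5.1]{Sak84}.
\item A pseudo-effective class of square zero that is not big is nef. Two nonzero nef classes whose sum is not big are proportional. Both statements follow from the Zariski decomposition and the Hodge index theorem.
\end{enumerate}

\subsection{The Bott extension}

The proposition is clear for curves, so let $n=\dim X\ge2$. Fix a very ample divisor $H$, and put $\langle x,y\rangle=x\cdot y\cdot H^{n-2}$. This form has signature $(1,\rho(X)-1)$ on $N^1(X)_\Rr$. Let $\mathcal P$ be the cone where $\langle x,x\rangle\ge0$ and $\langle x,H\rangle\ge0$.

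A \emph{test surface of degree $m$} is a resolution $T$ of an integral complete intersection surface of members of $|mH|$. A class in $\mathcal P$ is pseudo-effective on every test surface. Given a curve $C\subset X$ and $m\gg0$, a general complete intersection surface containing $C$ is integral and is smooth at the general point of $C$. It also passes through a general point of $X$ with a general tangent plane. We call a resolution on which the strict transform of $C$ is smooth a \emph{test surface through $C$}.

Write $d\varphi_\alpha=g_{\alpha\beta}\,d\varphi_\beta$, where $g_{\alpha\beta}=\tau_{\alpha\beta}'\circ\varphi_\beta$. The cocycle
\[
d\log g_{\alpha\beta}=\bigl((\tau''_{\alpha\beta}/\tau'_{\alpha\beta})\circ\varphi_\beta\bigr)\,d\varphi_\beta
\]
comes from a cocycle with values in $\Vv$. Since $\Vv$ has rank one, this gives Bott's relation $a^2=0$. It also defines an extension
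\begin{equation}\label{eq:bott}
0\to\Vv\to\Ee\to\Oo_X\to0,
\end{equation}
which is compatible with pullback and splits only if $a\equiv0$.

\begin{lem}\label{lem:unstable}
Assume that neither $a$ nor $-a$ is nef. Then $a\in\mathcal P$, and $\Ee$ has a saturated subsheaf $\Oo_X(-D)$ lifting the ideal of an effective divisor $D$, such that $a-2D\in\mathcal P$. Moreover, $\langle a,D_0\rangle<0$ for some component $D_0$ of $D$.
\end{lem}

\begin{proof}
Suppose that $\langle a,H\rangle\le0$, so that $-a\in\mathcal P$. On a test surface through any given curve, $\Vv$ is then a pseudo-effective line subsheaf of $\Omega^1_T$ of square zero. It is nef by (S1) and (S3). Thus $-a$ is nef, which we have excluded. Hence $\langle a,H\rangle>0$.

We have $c_1(\Ee)^2=0$ and $c_2(\Ee)=0$. If $\Ee$ were $H$-semistable, then $\operatorname{Sym}^2\Ee\otimes\Vv^\vee$ would be nef by \cite[Theorem~IV.4.1]{Nak04}. Its quotient $\Vv^\vee$ would be nef, which we have also excluded.

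So $\Ee$ has a saturated line subsheaf of degree greater than $-\frac12\langle a,H\rangle$. It is not contained in $\Vv$, so it has the form $\Oo_X(-D)$ with $D\ge0$ and $\langle a-2D,H\rangle>0$. We have $D\ne0$, because \eqref{eq:bott} does not split. The class $c_2(\Ee(D))=D\cdot(D-a)$ is effective. Thus $\langle a-2D,a-2D\rangle\ge0$, and $a-2D\in\mathcal P$.

Suppose that $\langle a,D_j\rangle\ge0$ for every component $D_j$ of $D$. Then
\[
0\le\langle a,a-2D\rangle=-2\langle a,D\rangle\le0.
\]
So $\langle a,D_j\rangle=0$ for all $j$, and $a-2D$ is proportional to $a$. Hence $D\equiv ca$ for some $c>0$. Since also $a^2=0$, Kleiman's criterion \cite[Theorem~9.6.3]{Kle05} gives $a|_{D_j}\equiv0$ for all $j$. Therefore $a$ is nef, a contradiction.
\end{proof}

\subsection{A pseudo-effective subsheaf of the cotangent bundle}

\begin{setup}\label{setup:unstable}
Assume that neither $a$ nor $-a$ is nef, and let $D$ be as in Lemma~\ref{lem:unstable}. The subsheaf $\Oo_X(-D)$ is a meromorphic splitting of \eqref{eq:bott}. It is given by meromorphic functions $u_\alpha$ on $U_\alpha$, with polar divisor $D$, such that
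\[
g_{\alpha\beta}u_\alpha=u_\beta+(\tau''_{\alpha\beta}/\tau'_{\alpha\beta})\circ\varphi_\beta.
\]
Differentiating gives
\begin{equation}\label{eq:du}
g_{\alpha\beta}\,du_\alpha-du_\beta\in\Oo_X(D)\,d\varphi_\beta.
\end{equation}
The component $D_0$ is not tangent, by Lemma~\ref{lem:tangent}(1). Hence $du_\alpha\wedge d\varphi_\alpha\ne0$. From now on we consider only test surfaces on which this form is defined and nonzero. This includes the test surfaces through a curve.
\end{setup}

By \eqref{eq:du}, the forms $d\varphi_\alpha$ and the sheaves $\Oo_X(-2D)\,du_\alpha$ generate a locally free subsheaf $\Qs\subset\Omega^1_X$ of rank two. On a test surface $T$, let $D_T\le D|_T$ be the polar divisor of the functions $u_\alpha|_T$. The same construction with $D_T$ gives $\Qs|_T\subset\Qs_T\subset\Omega^1_T$ and an exact sequence
\begin{equation}\label{eq:Q}
0\to\Vv|_T\to\Qs_T\to\Vv^\vee|_T(-2D_T)\to0.
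\end{equation}

\begin{lem}\label{lem:surface}
In Set-up~\ref{setup:unstable}, let $T$ be a test surface, let $a|_T=P+N$ be the Zariski decomposition, and put $z_T=P-N$. Then $z_T^2=0$ and $z_T\cdot H>0$. There is a saturated line subsheaf $\Ll_T\subset\Qs_T$ with the following properties.
\begin{enumerate}
\item $\Ll_T$ is not big and $\Ll_T-z_T$ is $\Qq$-effective. In particular, $z_T$ is nef.
\item $\Ll_T$ contains every line subsheaf of $\Qs_T$ of positive $H$-degree.
\end{enumerate}
\end{lem}

\begin{proof}
The class $a|_T$ is negative on the effective divisor $D_0|_T$, so $N\ne0$. Since $a^2=0$, we get $P^2=-N^2>0$. Thus $z_T^2=0$ and $z_T\cdot P>0$. So $z_T$ is pseudo-effective and $z_T\cdot H>0$.

By (S2), $H^1(T,\Oo_T(-a+\lfloor N\rfloor))=0$. Hence $\Oo_T(-\lfloor N\rfloor)$ lifts to $\Ee|_T$. Suppose that this lift and $\Oo_T(-D)$ are generically independent. Taking determinants shows that $\lfloor N\rfloor+D-a$ is effective, so $D\cdot P\ge P^2$. But $a-2D$ is pseudo-effective on $T$, so $P^2\ge2D\cdot P$. This contradicts $P^2>0$. The two lifts therefore define the same meromorphic splitting, and
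\[
D_T\le\lfloor N\rfloor.
\]

It follows that $\Oo_T(a-\lfloor2N\rfloor)$ is a subsheaf of the quotient in \eqref{eq:Q}. The obstruction to lifting it to $\Qs_T$ lies in $H^1(T,\Oo_T(-2a+\lfloor2N\rfloor))$, which vanishes by (S2). Let $\Ll_T$ be the saturation of a lift. Since $z_T=a-2N$, part (1) follows from (S1) and (S3). Part (2) holds because $\Ll_T\cdot H>0$, while $c_1(\Qs_T)=-2D_T$ has nonpositive $H$-degree.
\end{proof}

\subsection{From surfaces to \texorpdfstring{$X$}{X}}

\begin{lem}\label{lem:global-z}
In Set-up~\ref{setup:unstable}, there are a $\Qq$-divisor $z$ on $X$ and an integer $m_0>0$ with the following property. On every test surface $T$ whose degree is divisible by $m_0$, we have $z_T\equiv\kappa_T\,z|_T$ for some $\kappa_T>0$.
\end{lem}

\begin{proof}
For a general test surface we have $\Qs_T=\Qs|_T$, and $\Ll_T$ is its maximal destabilizing subsheaf. By the Mehta--Ramanathan theorem \cite{MR82}, there are a line subsheaf $\Ll\subset\Qs$ and an integer $m_0$ such that $\Ll_T=\Ll|_T$ for general $T$ of any degree $m$ divisible by $m_0$. In particular $\langle\Ll,H\rangle>0$. By Lemma~\ref{lem:surface}(2), $\Ll|_T\subset\Ll_T$ for every test surface.

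Fix such an $m$, and let $T_\eta$ be the generic complete intersection surface of degree $m$. The Zariski decomposition is unique, so it is defined over the field of definition of $T_\eta$. The total space of the family of complete intersections is a fiber product of projective bundles over $X$. Hence $\operatorname{Pic}(X)\to\operatorname{Pic}(T_\eta)$ is surjective. So there is a $\Qq$-divisor $z_m$ on $X$ with $z_m|_T\sim_\Qq z_T$ for very general $T$ of degree $m$. It satisfies
\[
\langle z_m,z_m\rangle=0,\qquad\langle z_m,H\rangle>0.
\]
By Lemma~\ref{lem:surface}(1) and semicontinuity, a fixed multiple of $\Ll-z_m$ has a nonzero section on every complete intersection surface of degree $m$.

Let $T$ be any test surface on which $\Ll-z_m$ is $\Qq$-effective. Then $z_m|_T$ is pseudo-effective of square zero, and both $z_m|_T$ and $z_T$ are bounded above by the non-big class $\Ll_T$. By (S3),
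\begin{equation}\label{eq:proportional}
z_m|_T\text{ is numerically a positive multiple of }z_T.
\end{equation}
This applies to all test surfaces of degree $m$.

It remains to compare $z_m$ with $z_{m_0}$. Take a complete intersection of degree $m$ in which each hypersurface is a union of $m/m_0$ very general members of $|m_0H|$. It is reduced, and its components are very general test surfaces of degree $m_0$. The divisor $\Ll-z_m$ is $\Qq$-effective on one of them. By \eqref{eq:proportional}, $\langle z_m,z_{m_0}\rangle=0$. Thus $z_m$ is numerically a positive multiple of $z_{m_0}$, and we may take $z=z_{m_0}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nef}]
If $a$ is nef we take $z=0$, so we may work in Set-up~\ref{setup:unstable}. Take $z$ from Lemma~\ref{lem:global-z}, and scale it so that $\langle z,H\rangle=\langle a,H\rangle$.

Let $C\subset X$ be a curve, and let $T$ be a test surface through $C$ of degree divisible by $m_0$. We also write $C$ for the strict transform. By Lemma~\ref{lem:surface}(1), $z|_T$ is nef. The class $a|_T-\kappa_Tz|_T\equiv2N$ is effective, so intersecting with $H$ gives $\kappa_T\le1$. Hence
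\[
(a+z)|_T\equiv2P+(1-\kappa_T)z|_T
\]
is nef. Since $C$ is arbitrary, $z$ and $a+z$ are nef on $X$.

Now suppose that $C$ is rational and $z\cdot C>0$. Write $\Ll_T\equiv z_T+G$ with $G\ge0$. Since $\Ll_T$ is not big, $z_T\cdot G=0$. So $C$ is not a component of $G$, and $\Ll_T\cdot C>0$. The map $\Ll_T|_C\to\Omega^1_C$ is therefore zero, which gives
\[
\Ll_T(C)\subset\Omega^1_T(\log C).
\]
But $z_T+C$ is big, because $z_T$ is nef and $z_T\cdot C>0$. So $\Ll_T(C)$ is big, contrary to (S1). Thus $z$ is rationally null.
\end{proof}

\subsection{Minimal models in corank one}

\begin{thm}\label{thm:corank-one-pairs}
Let $(X,\Ff,B)$ be a $\Qq$-factorial leafwise klt triple of corank one such that $K_\Ff+B$ is pseudo-effective. Then some $(K_\Ff+B)$-MMP ends with a minimal model.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:nef} on a resolution $\mu\colon X'\to X$. If $-a$ is nef, put $b=-a$.

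Otherwise we obtain a nef and rationally null $\Qq$-divisor $z'$ on $X'$ such that $\mu^*a+z'$ is nef. The fibers of $\mu$ are rationally chain connected, so $z'$ is $\mu$-numerically trivial \cite[IV.3.13]{Kol96}. Since $X$ is $\Qq$-factorial, the negativity lemma gives $z'=\mu^*z$, where $z=\mu_*z'$. By Theorem~\ref{thm:fibers}(2), $z$ is rationally null. In this case put $b=a+z$.

In both cases $b$ is a nef $\Qq$-divisor, $b-a$ is nef, and one of $b\pm a$ is rationally null. Let $n=\dim X$. Choose an integer $t>0$ such that $tb$ is Cartier, and put $M=(2n+1)tb$. Then
\[
K_X+B+M=(K_\Ff+B)+(b-a)+(M-b)
\]
is pseudo-effective. Run the $(K_X+B+M)$-MMP with scaling of an ample divisor. It terminates by Theorem~\ref{thm:gpair}.

Let $R$ be the first ray of this MMP. It is $(K_X+B)$-negative, so it is spanned by a rational curve $C$ with $(K_X+B)\cdot C\ge-2n$. This forces $b\cdot C=0$. Since $C$ is rational, $a\cdot C=0$ as well. Thus $R$ is $(K_\Ff+B)$-negative, and Proposition~\ref{prop:step} applies.

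Both $a$ and $b$ descend to the base of the contraction. Hence the transform of $tb$ is nef and Cartier. A rationally null class that descends to the base has a rationally null transform, by Theorem~\ref{thm:fibers}(2) applied to a common resolution. We may therefore repeat the argument. So the whole sequence is a $(K_\Ff+B)$-MMP. Let $(X_k,\Ff_k,B_k)$ be its last term.

If $K_{\Ff_k}+B_k$ is not nef, then Proposition~\ref{prop:rays} gives a rational curve $C$ with $a_k\cdot C=0$ and $(K_{X_k}+B_k)\cdot C<0$. Then $b_k\cdot C=0$, which contradicts the nefness of $K_{X_k}+B_k+M_k$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The triple $(X,\Ff,0)$ is leafwise klt, so the $K_\Ff$-MMP can be run by Section~\ref{sec:mmp}. Part (3) is Theorem~\ref{thm:mfs}. Part (1) is a special case of part (2), because a big class is positive on every nonzero movable class.

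Assume that $K_\Ff$ is pseudo-effective. Then a finite $K_\Ff$-MMP ends with a minimal model. Suppose that there is an infinite one, and let $\gamma$ be the class given by Theorem~\ref{thm:termination}. Then $K_\Ff\cdot\gamma=a\cdot\gamma=0$, so $K_X\cdot\gamma=0$. The normal bundle $T_X/\Ff=\Vv^\vee$ is $\gamma$-semistable of slope zero.

Suppose that $\Ff$ is not $\gamma$-semistable. Its maximal destabilizing subsheaf then has positive slope and is closed under the bracket. By \cite[Theorem~1.1]{CP19}, its general leaves are algebraic and rationally connected. Hence there is a free rational curve $C$ tangent to $\Ff$, and
\[
K_\Ff\cdot C=K_X\cdot C<0.
\]
This contradicts the pseudo-effectivity of $K_\Ff$. So $T_X$ is an extension of $\gamma$-semistable bundles of slope zero, and $\gamma$ is neutral for $\Ff$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general-type}]
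The variety is not uniruled, so $K_\Ff$ is pseudo-effective by Theorem~\ref{thm:main}(3). Since $K_X$ is big, there is no neutral class. Theorem~\ref{thm:main}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corank-one}]
Apply Theorem~\ref{thm:corank-one-pairs} with $B=0$.
\end{proof}

\end{document}
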